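\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\UU}{\mathcal U}
\newcommand{\FF}{\mathcal F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}\par\smallskip\noindent}
\renewcommand\Re{\mathrm{Re}\,}
\renewcommand\Im{\mathrm{Im}\,}

\begin{document}
\title[Sobolev norms for $2d$ NLS with harmonic potential]{Upper and lower bounds on the growth of Sobolev norms for $2d$ NLS with harmonic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

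\begin{abstract}
For the cubic NLS on $\R^2$ with harmonic potential, we show that the Sobolev norm of order $s>1$ of a solution bounded in the energy space grows at most like $(t^{1/2}\log t)^{s-1}$. The best previous bound was $t^{2(s-1)/3+\varepsilon}$. The exponent $(s-1)/2$ is optimal among estimates whose constant depends only on the energy norm. We also show that, for every $s>1$, generic solutions of the defocusing equation are unbounded: along a sequence of times they grow at least like a power of $\log t$.
\end{abstract}
\maketitle

\section{Introduction}

The transfer of energy to high frequencies by a nonlinear Schr\"odinger flow is usually measured by the growth of Sobolev norms above the energy level. Polynomial upper bounds go back to Bourgain \cite{B1} and Staffilani \cite{St}. Lower bounds are scarcer. For the defocusing cubic equation, growth by an arbitrary finite factor on $\T^2$ was found in \cite{CKSTT2} and quantified in \cite{GK}. Unbounded orbits were constructed on $\R\times\T^2$ in \cite{HPTV}, and recently on $\T^2$ by Chen \cite{Chen}.

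This paper treats both questions for
\begin{equation}\label{nls}
\begin{cases}
i\partial_tu=Au+\kappa|u|^2u,\quad (t,x)\in\R\times\R^2,\\
u(0)=\varphi\in\HH^s,
\end{cases}
\end{equation}
where $A=-\Delta+|x|^2$, $\kappa\in\{1,-1\}$ and $\|\varphi\|_{\HH^s}=\|A^{s/2}\varphi\|_{L^2}$. Up to complex conjugation, this is the equation studied by Planchon, Tzvetkov and Visciglia \cite{PTV}. We write $D^s=(-\Delta)^{s/2}$ and $\|\cdot\|=\|\cdot\|_{L^2(\R^2)}$, and we use freely the equivalence (see \cite{DG})
\[
\|f\|_{\HH^s}\sim\|D^sf\|+\|\la x\ra^sf\|,\qquad s\ge0 .
\]
For $s>1$ the space $\HH^s$ is an algebra, so \eqref{nls} is locally well posed, with a lifespan depending on $\|\varphi\|_{\HH^s}$. The mass $\|u\|^2$ and the energy $\|u\|_{\HH^1}^2+\frac\kappa2\|u\|_{L^4}^4$ are conserved. If $\kappa=1$, or if the mass is small, they bound the $\HH^1$ norm, and the solution is global.

Our first result is an upper bound.

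\begin{thm}\label{upper}
Let $s>1$ and $R>0$. There exists $C=C(s,R)$ such that every solution $u\in\mathcal C(I;\HH^s)$ of \eqref{nls} on an interval $I\ni0$, with $\sup_I\|u(t)\|_{\HH^1}\le R$, satisfies
\[
\|u(t)\|_{\HH^s}\le C\|\varphi\|_{\HH^s}+C\big(\la t\ra^{1/2}\log(2+|t|)\big)^{s-1},\qquad t\in I .
\]
\end{thm}

The bound $\la t\ra^{2(s-1)/3+\varepsilon}$ was proved in \cite{PTV} for even integers $s$. Song, Zhang and Zheng \cite{SZZ} extended it to all $s>1$ in the defocusing case, and this appears to be the best earlier result. The exponent $(s-1)/2+\varepsilon$ is known for the cubic equation on $\R\times\T$, by work of Takaoka \cite{Tak}.

The next theorem shows that the power of $t$ in Theorem \ref{upper} cannot be lowered. It also shows that some power of $t$ is needed even for data bounded in $\HH^s$.

\begin{thm}\label{sharp}
Let $s>1$ and $R>0$, and set $t_k=k\pi/2$.
\begin{enumerate}
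\item[(i)] For every $K>0$ there exists $c>0$ such that, for every large integer $k$, there is a global Schwartz solution of \eqref{nls} with
\[
\sup_{t\in\R}\|u(t)\|_{\HH^1}\le R,\qquad \|u(t_k)\|_{\HH^s}\ge K\|\varphi\|_{\HH^s}+c\,t_k^{\frac{s-1}2}.
\]
\item[(ii)] For every large integer $k$ there is a global Schwartz solution of \eqref{nls} with
\[
\|\varphi\|_{\HH^s}\le R,\qquad \|u(t_k)\|_{\HH^s}\ge t_k^{\frac{s-1}{s+11}}.
\]
\end{enumerate}
\end{thm}

In Theorem \ref{sharp} the solution depends on $k$. Whether a single solution of the defocusing equation can be unbounded was asked in \cite{PTV}. This is in fact the generic behavior.

\begin{thm}\label{generic}
Let $s>1$. There is a dense $G_\delta$ subset of $\HH^s$ such that, for $\varphi$ in this set, the solution of \eqref{nls} either blows up at a finite positive time or satisfies
\[
\limsup_{t\to+\infty}\frac{\|u(t)\|_{\HH^s}}{(\log t)^\beta}=+\infty\qquad\text{for every }\beta<\frac{s-1}{2s+1}.
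\]
\end{thm}

Blow-up does not occur if $\kappa=1$ or if the mass is small. In those cases the conclusion also holds for the usual $H^s$ norm (Remark \ref{usual}). Unbounded solutions were known when a suitable time dependent potential is added to the linear equation \cite{FR} or to the cubic one \cite{Chab}. Those constructions, like ours, exploit the dilation symmetry of the problem. Baire arguments were used to produce unbounded orbits for other models by Hani \cite{H} and by G\'erard and Grellier \cite{GG}.

Two questions are left open. We do not know whether the logarithm in Theorem \ref{upper} can be removed. Nor do we know whether one fixed solution can grow like $t^{(s-1)/2}$, or like any power of $t$. Thus the optimality we prove is that of the uniform estimate, not of the rate of an individual orbit.

Let us outline the proofs. By the lens transform, the flow over a time $\pi/2$ is the scattering map of the cubic NLS on $\R^2$ (see \cite{Ca,Tao}). Theorem \ref{upper} follows from an estimate on the variation of a truncated Sobolev norm under this map. That estimate adapts the resonant decomposition and the angular refinement of \cite{CKSTT1}, which Sohinger \cite{So} first applied to the growth of norms.

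The lower bounds come from an instability of the Gaussian in the continuous resonant equation of \cite{FGH,GHT}. A light ring placed at $|x|\approx2N$ precesses in phase space under the action of the Gaussian, and it reaches frequency $2N$ in a time of order $N^3$. Rescaling this solution gives Theorem \ref{sharp}. For Theorem \ref{generic} we insert a concentrated copy of it far from an arbitrary datum. We then show that it follows the resonant dynamics unless the norm of the whole solution has already grown.

\section{The lens transform and linear estimates}

Let $\FF$ be the unitary Fourier transform and $\la f,g\ra=\int f\bar g$. Recall that $e^{-i\pi A/4}=-i\FF$ and $e^{-i\pi A/2}f=-f(-\,\cdot)$. Set $t_k=k\pi/2$ and $I_k=[t_k-\frac\pi4,t_k+\frac\pi4]$. The \emph{profile} of a solution $u$ is $f(t)=e^{itA}u(t)$.

The operator $e^{it_kA}$ commutes with the nonlinearity. For $|t|<\pi/4$ we define $v_k$ by the lens transform,
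\begin{equation}\label{lens}
e^{it_kA}u(t_k+t,x)=\frac{e^{-\frac i2|x|^2\tan2t}}{\cos 2t}\,v_k\Big(\tau,\frac x{\cos2t}\Big),\qquad\tau=\frac{\tan 2t}2 .
\end{equation}
A direct computation (see \cite{Tao}) gives
\begin{equation}\label{flat}
i\partial_\tau v_k+\Delta v_k=\kappa|v_k|^2v_k,\qquad e^{-i\tau\Delta}v_k(\tau)=f(t_k+t).
\end{equation}
The transform preserves the norms $L^p_tL^q_x$ with $\frac1p+\frac1q=\frac12$, and it maps linear solutions to linear solutions.

Besides the Strichartz estimates, we need the following two bounds:
\begin{align}
\|\la x\ra^se^{-itA}f\|_{L^4(I_0\times\R^2)}&\lesssim\|f\|_{\HH^s},\qquad s\ge0,\label{weighted}\\
\|e^{i\tau\Delta}f\cdot e^{i\tau\Delta}g\|_{L^2(\R^3)}&\lesssim\|f\|_{H^{-1/4}}\|g\|_{H^{1/4}}.\label{bilinear}
\end{align}
For integer $s$, \eqref{weighted} follows from $x_je^{-itA}=e^{-itA}(x_j\cos2t-i\sin2t\,\partial_j)$, and the general case follows by interpolation. Estimate \eqref{bilinear} is obtained by summing Bourgain's bilinear estimate \cite{B2}, which gains $(M/N)^{1/2}$ for dyadic frequencies $M\le N$.

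\begin{lem}\label{persist}
Let $s>1$, and let $u$ be an $\HH^s$ solution on an interval $J\subset I_k$ with $\sup_J\|u\|_{\HH^1}\le R$. For $\sigma\in\{1,s\}$, $t'\in J$ and every interval $J'\subset J$,
\[
\int_{J'}\|\partial_tf\|_{H^\sigma}\,dt\le C(s,R)\,|J'|^{2/3}\|f(t')\|_{H^\sigma}.
\]
\end{lem}

\begin{proof}
By \eqref{flat} and the fractional Leibniz rule, the left-hand side is at most $C\|v_k\|^2_{L^3L^6}\|\la D\ra^\sigma v_k\|_{L^3L^6}$, with norms taken over the image of $J'$. By Sobolev embedding, $\|v_k\|_{L^3L^6}=\|u\|_{L^3(J';L^6)}\lesssim R|J'|^{1/3}$. Cut $J$ into $C(s,R)$ intervals on which this quantity is small. The Strichartz estimates then give $\|\la D\ra^\sigma v_k\|_{L^3L^6}\le C(s,R)\|f(t')\|_{H^\sigma}$ over the image of $J$.
\end{proof}

\begin{remark}\label{usual}
The solution $u(\cdot+\frac\pi4)$ has profile $-i\FF f(\cdot+\frac\pi4)$. Hence every estimate on $\|D^sf\|$ yields the same estimate on $\||x|^sf\|$. In particular, Lemma \ref{persist} gives $\|u(t)\|_{\HH^s}\lesssim\|u(t)\|_{H^s}+\|u(t+\frac\pi4)\|_{H^s}$ for solutions bounded in $\HH^1$.
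\end{remark}

We now introduce the resonant nonlinearity $\TT$, defined by $\la\TT(f),\psi\ra=\QQ(f,f,f,\psi)$, where
\begin{equation}\label{Q}
\begin{aligned}
\QQ(f_1,f_2,f_3,f_4)&=4\int_\R\int e^{i\tau\Delta}f_1\,\overline{e^{i\tau\Delta}f_2}\,e^{i\tau\Delta}f_3\,\overline{e^{i\tau\Delta}f_4}\,dy\,d\tau\\
&=4\int_{I_0}\int e^{-itA}f_1\,\overline{e^{-itA}f_2}\,e^{-itA}f_3\,\overline{e^{-itA}f_4}\,dx\,dt .
\end{aligned}
\end{equation}
The facts below can be found in \cite{FGH,GHT}. The last integrand is $\frac\pi2$-periodic in $t$, so $\QQ$ is invariant under $e^{-itA}$, and in particular under $\FF$. It is therefore invariant under the three-dimensional Lie group $\mathbb G$ of unitary operators generated by $e^{ia\Delta}$, $e^{ia|x|^2}$ and the dilations $f\mapsto\lambda f(\lambda\,\cdot)$.

The Strichartz estimates, the Leibniz rule and the invariance under $\FF$ give $\|\TT(f)\|_{\HH^\sigma}\le C_\sigma\|f\|^2\|f\|_{\HH^\sigma}$ for integers $\sigma\ge0$. Hence the equation
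\begin{equation}\label{cr}
i\partial_tg=\kappa\TT(g)
\end{equation}
is globally well posed in the Schwartz class. It conserves $\|g\|$, $\|\nabla g\|$, $\|xg\|$ and $\QQ(g,g,g,g)$, and
\begin{equation}\label{exp}
\|g(t)\|_{\HH^\sigma}\le e^{C_\sigma|t|\|g(0)\|^2}\|g(0)\|_{\HH^\sigma}.
\end{equation}
Finally, \eqref{bilinear} and the invariance under $\FF$ give a Lipschitz bound in a weak norm:
\begin{equation}\label{lip}
|\la\TT(f)-\TT(g),\psi\ra|\lesssim(\|f\|+\|g\|)^2\,\|\la y\ra^{-1/4}(f-g)\|\,\|\la y\ra^{1/4}\psi\| .
\end{equation}

\section{Truncated energies and proof of Theorem \ref{upper}}

For $N\ge2$ we set
\[
W(\xi)=\big(N^{2-2s}|\xi|^{2s}-N^2\big)_+,\qquad Y_N(f)=\int W|\hat f|^2\,d\xi .
\]
Note that
\begin{equation}\label{Wcomp}
W\le N^{2-2s}|\xi|^{2s}\le W+|\xi|^2 .
\end{equation}
Let $\Gamma=\{\xi_1-\xi_2+\xi_3-\xi_4=0\}$, with the measure $d\xi_1d\xi_3d\xi_4$, and let $\Omega=|\xi_1|^2-|\xi_2|^2+|\xi_3|^2-|\xi_4|^2$. The shell of dyadic size $K\ge1$ is $\{K\le\la\xi\ra<2K\}$.

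\begin{lem}\label{angular}
Let $F_1,\dots,F_4\ge0$ be supported in shells whose sizes, listed in decreasing order, are $K_1\ge K_2\ge K_3\ge K_4$. For $0<\mu\le K_3^2/2$,
\[
\int_{\Gamma\cap\{|\Omega|\le\mu\}}\prod_jF_j(\xi_j)\lesssim\mu\,\frac{K_4}{K_3}\prod_j\|F_j\| .
\]
\end{lem}

\begin{proof}
{\em First case: $K_4>K_3/16$.} Choose a Schwartz function $\phi$ with $\int e^{-i\tau\Omega}\phi(\tau)d\tau\ge\mathbf 1_{[-1,1]}(\Omega)$. The integral is at most
\[
C\mu\iint|\phi(\mu\tau)|\prod_j|e^{i\tau\Delta}\FF^{-1}F_j|\,dy\,d\tau,
\]
and the $L^4$ Strichartz estimate concludes.

{\em Second case: $K_4\le K_3/16$.} By symmetry, assume that $\xi_4$ lies in the smallest shell. Fix $\xi_4$ and put $a=\xi_1-\xi_4$, $b=\xi_3-\xi_4$. Then $\xi_2=\xi_4+a+b$ and $\Omega=-2a\cdot b$. Moreover $|a|,|b|\ge\frac34K_3$, and $|a|\sim\alpha$, $|b|\sim\beta$, where $\alpha,\beta\ge K_3$ are the sizes of the shells of $\xi_1,\xi_3$.

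Write $a=re_\theta$ and $b=r'e_{\theta+\psi}$, with $e_\theta=(\cos\theta,\sin\theta)$. The condition $|\Omega|\le\mu$ confines $\psi$ to a set of measure $O(\mu/(\alpha\beta))$ on which $|\cos\psi|\le\frac12$. For fixed $\theta$ and $\psi$, the map $(r,r')\mapsto a+b$ has Jacobian $|\sin\psi|\ge\frac12$. Cauchy--Schwarz in $(r,r')$, and then in $\theta$, gives
\begin{align*}
\int F_1F_2F_3\,rr'\,dr\,dr'\,d\theta&\lesssim\alpha\beta\,\|F_2\|\int\|F_1(\xi_4+re_\theta)\|_{L^2(dr)}\|F_3(\xi_4+r'e_{\theta+\psi})\|_{L^2(dr')}\,d\theta\\
&\lesssim(\alpha\beta)^{1/2}\|F_1\|\|F_2\|\|F_3\| .
\end{align*}
It remains to integrate in $\psi$, and then in $\xi_4$ using $\|F_4\|_{L^1}\lesssim K_4\|F_4\|$.
\end{proof}

\begin{prop}\label{increment}
Under the assumptions of Lemma \ref{persist}, for all $t',t''\in J$ and $N\ge2$,
\[
|Y_N(f(t''))-Y_N(f(t'))|\le C(s,R)\,\frac{\log^2N}{N^2}\,\big(1+Y_N(f(t'))\big).
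\]
\end{prop}

\begin{proof}
Let $\Lambda^2=1+Y_N(f(t'))$ and $\|f\|_X=\|f\|_{H^1}+N^{1-s}\|f\|_{H^s}$. By \eqref{Wcomp} and Lemma \ref{persist}, we have $\sup_J\|f\|_X\lesssim\Lambda$ and $\int_{J'}\|\partial_tf\|_X\lesssim|J'|^{2/3}\Lambda$. The times with $|\tau|\ge N^3$ form two intervals of length $O(N^{-3})$ in the variable $t$. They contribute $O(N^{-2}\Lambda^2)$. We may therefore work on an interval $[\tau_1,\tau_2]\subset[-N^3,N^3]$.

Regard $f$ as a function of $\tau$. By \eqref{flat} and symmetrization,
\[
\frac d{d\tau}Y_N(f)=-\frac{\kappa}{8\pi^2}\,\Im\int_\Gamma m\,e^{-i\tau\Omega}\hat f(\xi_1)\overline{\hat f(\xi_2)}\hat f(\xi_3)\overline{\hat f(\xi_4)},
\]
where $m=W(\xi_1)-W(\xi_2)+W(\xi_3)-W(\xi_4)$. Put
\[
F(\xi)=|\hat f(\tau_1,\xi)|+\int_{\tau_1}^{\tau_2}|\partial_\tau\hat f(\tau,\xi)|\,d\tau .
\]
Minkowski's inequality and Lemma \ref{persist} give $\|\la\xi\ra F\|\lesssim1$ and $\|\la\xi\ra\la\xi/N\ra^{s-1}F\|\lesssim\Lambda$. In particular $F\in L^1$, and the integrals above converge absolutely. The integral of $e^{-i\tau\Omega}$ over any subinterval of $[\tau_1,\tau_2]$ is at most $2\min(N^3,|\Omega|^{-1})$ in modulus. An integration by parts in $\tau$ thus bounds the variation of $Y_N$ by a constant times
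\begin{equation}\label{positive}
\int_\Gamma|m|\min(N^3,|\Omega|^{-1})\prod_jF(\xi_j).
\end{equation}

Decompose $F=\sum F_K$ into shells, and let $K_1\ge\dots\ge K_4$ be the ordered sizes in a given term. The term vanishes unless $K_1\sim K_2\gtrsim N$. We claim that
\[
|m|\lesssim\rho\,(|\Omega|+K_3^2),\qquad\rho=(K_1/N)^{2s-2}.
\]
Indeed, on the relevant range $W$ is a Lipschitz function of $|\xi|^2$, with constant $O(\rho)$, and it vanishes at $0$. If the two largest frequencies carry opposite signs in $\Omega$, their squares differ by at most $|\Omega|+CK_3^2$. If they carry the same sign, the sum of their squares obeys this bound. The claim follows in both cases. Consequently
\[
|m|\min(N^3,|\Omega|^{-1})\lesssim\rho\Big(1+K_3^2\sum_\mu\mu^{-1}\mathbf 1_{|\Omega|\le\mu}\Big),
\]
where the sum runs over the $O(\log 2K_1)$ dyadic numbers $\mu\in[N^{-3},K_3^2/2]$.

For the term $1$ we use Young's inequality, placing the two lowest frequencies in $L^1$. For the other terms we use Lemma \ref{angular}. The total contribution is at most $C\rho K_3K_4\log(2K_1)\prod_j\|F_{K_j}\|$. With $x_K=K\|F_K\|$ and $y_K=\la K/N\ra^{s-1}x_K$, we conclude that \eqref{positive} is bounded by
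\[
C\sum_{K_1\sim K_2\gtrsim N}\frac{\log 2K_1}{K_1^2}\,y_{K_1}y_{K_2}\Big(\sum_{K\le K_1}x_K\Big)^2\lesssim\frac{\log^2N}{N^2}\Lambda^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Iterating Proposition \ref{increment} over the intervals $I_k$ gives
\[
1+Y_N(f(t))\le\big(1+Y_N(f(0))\big)\exp\big(C\la t\ra N^{-2}\log^2N\big).
\]
Choose $N=4\la t\ra^{1/2}\log(2+|t|)$, so that the exponential is bounded. By \eqref{Wcomp} we obtain $\|D^sf(t)\|\lesssim\|D^sf(0)\|+N^{s-1}$. The choice of initial time played no role. By Remark \ref{usual}, the same estimate therefore holds for $\||x|^sf\|$. Since $\|u(t)\|_{\HH^s}=\|f(t)\|_{\HH^s}$, the proof is complete.
\end{proof}

\section{The resonant equation near the Gaussian}

Both lower bounds rest on the following proposition. It applies to approximate solutions of \eqref{cr} as well as exact ones.

\begin{prop}\label{growth}
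For every large integer $N$ there exist a time $T_N\sim N^3$ and a real radial Schwartz function $g_N$ such that
\begin{equation}\label{data}
\|g_N\|=1,\quad\|g_N\|_{\HH^1}\le C,\quad\|g_N\|_{H^\sigma}\le C_\sigma,\quad\|g_N\|_{\HH^\sigma}\le C_\sigma N^\sigma\qquad(\sigma\ge0),
\end{equation}
and the following holds. Let $g$ be continuous and piecewise $C^1$ on $[0,T_N]$, with values in the radial Schwartz functions. Assume that $g(0)=g_N$ and $\|i\partial_tg-\kappa\TT(g)\|_{\HH^1}\le N^{-7}$. Then, for $s>1$ and $N\ge N_0(s)$,
\[
\|D^sg(T_N)\|\ge c_s\frac{N^{s-1}}{\log N}.
\]
\end{prop}

We work in the orthonormal basis of radial functions $h_n=\pi^{-1/2}L_n(|x|^2)e^{-|x|^2/2}$, where $L_n$ are the Laguerre polynomials. Thus $Ah_n=(4n+2)h_n$. The resonant system in this basis has been studied in \cite{GHT,BBCE}. The operator $Bh_n=(n+1)h_{n+1}$ satisfies
\begin{equation}\label{B}
-\Delta=\tfrac12A+B+B^*,\qquad x\cdot\nabla+1=B-B^*,\qquad[B^*,B]=\tfrac12A .
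\end{equation}
The coefficients $C_{jkln}=\QQ(h_j,h_k,h_l,h_n)$ vanish unless $j+l=k+n$. We show in the appendix that
\begin{equation}\label{coef}
C_{a,a+b,b,0}=\gamma_a\gamma_b,\qquad\gamma_n=4^{-n}\binom{2n}n .
\end{equation}
We have
\[
\gamma_n=(\pi n)^{-1/2}\big(1+O(1/n)\big),\qquad\gamma_n-\gamma_{n+1}=\frac{\gamma_n}{2n+2},\qquad\sum_{a+b=n}\gamma_a\gamma_b=1 .
\]
In particular $(\gamma_n)$ is decreasing and convex.

\begin{proof}[Proof of Proposition \ref{growth}]
After conjugating $g$ if necessary, we may take $\kappa=1$. Set
\[
\delta=\frac1{\log N},\quad\epsilon=\frac\delta N,\quad n_0=N^2,\quad\nu=\frac{\gamma_{n_0}}{n_0},\quad q=\epsilon^2\gamma_{n_0}=\nu\delta^2,\quad T_N=\frac\pi\nu .
\]
Then $\nu\sim N^{-3}$, $qT_N=\pi\delta^2$ and $\epsilon^3+N^{-4}=o(q)$. All $o(\cdot)$ refer to $N\to\infty$ and are uniform in time.

\step{First step: the initial datum.}
Fix a real nonzero $\phi\in C_c^\infty(-1,1)$. Normalize $\phi(|x|-2N)$ in $L^2$, remove its components on $h_0$ and $h_1$, which are $O(e^{-N^2})$, and normalize again. The resulting function $w=\sum_{n\ge2}w_nh_n$ satisfies $\|w\|_{H^\sigma}\le C_\sigma$, $\|w\|_{\HH^\sigma}\le C_\sigma N^\sigma$ and $\|(A-4N^2)w\|\lesssim N$. The last bound gives
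\begin{equation}\label{variance}
\sum(n-n_0)^2w_n^2\lesssim N^2 .
\end{equation}
We take $g_N=(1-\epsilon^2)^{1/2}h_0+\epsilon w$, which satisfies \eqref{data}.

Let $\gamma'=\gamma_{n_0+1}-\gamma_{n_0}$ and $\Phi(n)=\gamma_n-\gamma_{n_0}-\gamma'(n-n_0)$. The properties of $\gamma_n$ give $0\le\Phi(n)\lesssim N^{-4}(n-n_0)^2$. They also give, for fixed $\theta>0$ and large $N$,
\begin{equation}\label{convex}
\Phi(n)\ge c_\theta(\gamma_n+\nu n)\qquad\text{if }|n-n_0|\ge\theta n_0 .
\end{equation}

\step{Second step: a moving frame.}
Let $\UU(t)\in\mathbb G$ solve $i\partial_t\UU=(\zeta B+\bar\zeta B^*)\UU$ with $\UU(0)=\mathrm{Id}$, for a complex function $\zeta$ chosen below. Write $c=\UU g=\sum c_nh_n$. Since $\UU$ commutes with $\TT$,
\begin{equation}\label{frame}
i\dot c_n=\TT(c)_n+\zeta nc_{n-1}+\bar\zeta(n+1)c_{n+1}+e_n,\qquad e=\UU\big(i\partial_tg-\TT(g)\big).
\end{equation}
As long as $|c_0|>2|c_2|$, we define $\zeta$ by
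\[
\TT(c)_1+\zeta c_0+2\bar\zeta c_2+e_1=0 .
\]
This is an ordinary differential equation for $\UU$ on $\mathbb G$, and along its solution $c_1\equiv0$. Put
\[
r=\sum_{n\ge2}c_nh_n,\quad p=|c_0|^2,\quad\Theta=\sum_{n\ge2}\gamma_n|c_n|^2,\quad E=\sum n|c_n|^2,\quad Z=\sum_{n\ge2}(n+1)c_n\bar c_{n+1}.
\]
By \eqref{B},
\begin{equation}\label{kinetic}
\|\nabla r\|^2=2E+\|r\|^2+2\Re Z .
\end{equation}
At time $0$ we have $\|r\|=\epsilon$, $\|\nabla r\|\lesssim\epsilon$, and $Z$ is real. Using \eqref{variance} and the upper bound on $\Phi$, we get
\[
\Theta(0)=q+o(q),\qquad E(0)=\delta^2+o(\delta^2),\qquad Z(0)=-\delta^2+o(\delta^2).
\]

We argue by continuity, on a subinterval of $[0,T_N]$ starting at $0$ on which
\begin{equation}\label{boot}
\|r\|\le2\epsilon,\qquad\Theta\le2q,\qquad E\le2\delta^2,\qquad\int_0^t|\zeta|\le\delta .
\end{equation}
Conjugation by $\UU^{\pm1}$ acts on the pairs $(x_j,-i\partial_j)$ by a $2\times2$ matrix equal to $\mathrm{Id}+O(\int_0^t|\zeta|)$. Hence $\|e\|_{\HH^1}\lesssim N^{-7}$. It follows that $\|c\|^2$ and $\QQ(c,c,c,c)$ vary by $O(N^{-4})=o(q)$.

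From now on the indices $a,b$ are at least $2$. Formula \eqref{coef} and $c_1=0$ give
\begin{align}
\TT(c)_0&=(p+2\Theta)c_0+S,\qquad S=\sum_{a,b}\gamma_a\gamma_bc_ac_b\bar c_{a+b},\label{T0}\\
\TT(c)_1&=c_0\sum_b\gamma_b\bar c_bc_{b+1}+\TT(r)_1,\label{T1}\\
\TT(c)_n&=2p\gamma_nc_n+\bar c_0\sum_{a+b=n}\gamma_a\gamma_bc_ac_b+2c_0\gamma_n\sum_b\gamma_b\bar c_bc_{n+b}+\TT(r)_n,\quad n\ge2 .\label{Tn}
\end{align}
Since $\|\TT(r)\|\lesssim\epsilon^3$, \eqref{T1} and the definition of $\zeta$ yield
\begin{equation}\label{zeta}
|\zeta|\lesssim q,\qquad\bar\zeta=-\sum_b\gamma_bc_b\bar c_{b+1}+o(q).
\end{equation}
The term $\TT(c)$ in \eqref{frame} does not contribute to $\dot E$ or $\dot Z$, because $\QQ$ is invariant under $\mathbb G$. So \eqref{B} gives
\begin{equation}\label{EZ}
\dot E=2\Im(\zeta Z)+O(N^{-7}),\qquad\dot Z=i\bar\zeta\,(2E+\|c\|^2)+O(N^{-7}).
\end{equation}
As $|Z|\lesssim E$, we obtain $\int_0^t|\zeta|\lesssim\delta^2$ and $E=\delta^2+o(\delta^2)$. This improves the last two bounds in \eqref{boot}.

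\step{Third step: the Gaussian keeps its mass.}
We show that $p=p(0)+o(q)$. By \eqref{frame} and \eqref{T0}, $\dot p=2\Im(\bar c_0S)+O(N^{-7})$. We remove this term by a normal form. The divisors
\[
d_{ab}=1-2\gamma_a-2\gamma_b+2\gamma_{a+b}
\]
are symmetric and satisfy $0\le d_{a+1,b}-d_{ab}\le\gamma_a/(a+1)$ by convexity. Hence $d_{ab}\ge d_{22}=3/64$. Set
\[
K_{ab}=\frac{\gamma_a\gamma_b}{d_{ab}},\qquad K_{1b}=K_{a1}=0,\qquad\Sigma=\sum_{a,b}K_{ab}c_ac_b\bar c_{a+b}.
\]
Then
\begin{equation}\label{symbol}
K_{ab}+a|K_{a\pm1,b}-K_{ab}|+b|K_{a,b\pm1}-K_{ab}|\lesssim\gamma_a\gamma_b .
\end{equation}

Define $U_n=\sum_{a+b=n}\gamma_a\gamma_b|c_ac_b|$ and $U_n'=\gamma_n\sum_b\gamma_b|c_bc_{n+b}|$ for $n\ge2$. Cauchy--Schwarz and $\sum_{a+b=n}\gamma_a\gamma_b\le1$ give $\|U\|_{\ell^2}\le\Theta$. In particular
\begin{equation}\label{cubic}
\sum_{a,b}\gamma_a\gamma_b|c_ac_bc_{a+b+j}|\lesssim\epsilon q,\qquad j\in\{-1,0,1\},
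\end{equation}
so $|S|+|\Sigma|\lesssim\epsilon q$. Next, $\sum_{n+b=l}\gamma_n^2\gamma_b\lesssim\gamma_l\log l\lesssim(\gamma_l+N^{-1})\log N$. Cauchy--Schwarz then gives
\[
\|U'\|_{\ell^2}^2\le\Theta\sum_{l\ge4}|c_l|^2\sum_{n+b=l}\gamma_n^2\gamma_b\lesssim q^2\log N .
\]

We now differentiate $\bar c_0\Sigma$ and sort the terms.
\begin{itemize}
\item The terms $pc_0$ in \eqref{T0} and $2p\gamma_nc_n$ in \eqref{Tn} contribute exactly $ip\,\bar c_0S$.
\item The rest of \eqref{T0} contributes $O(\epsilon q^2)$, and $e$ contributes $O(N^{-7})$.
\item The derivatives of $\Sigma$ with respect to $c_n$ and $\bar c_n$ are $O(U_n+U_n')$. So the rest of \eqref{Tn} contributes $O(q^2\log N+q\epsilon^3\sqrt{\log N})$.
\item After shifting indices and using $c_1=0$, the terms containing $\zeta$ contribute $-i\bar c_0$ times
\begin{multline*}
\zeta\sum_{a,b}\big[(a+1)K_{a+1,b}+(b+1)K_{a,b+1}-(a+b+1)K_{ab}\big]c_ac_b\bar c_{a+b+1}\\
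+\bar\zeta\sum_{a,b}\big[aK_{a-1,b}+bK_{a,b-1}-(a+b)K_{ab}\big]c_ac_b\bar c_{a+b-1}.
\end{multline*}
Both brackets are $O(\gamma_a\gamma_b)$ by \eqref{symbol}. By \eqref{zeta} and \eqref{cubic}, this contribution is $O(\epsilon q^2)$.
\end{itemize}
Altogether,
\[
\frac d{dt}\Big(\frac{p^2}2+2\Re(\bar c_0\Sigma)\Big)=O\big(q^2\log N+q\epsilon^3\sqrt{\log N}+N^{-7}\big).
\]
The integral of the right-hand side over $[0,T_N]$ is $O(\delta q+N^{-4})=o(q)$. Thus $p=p(0)+o(q)$.

Since $\|c\|^2=p+\|r\|^2$ and $\QQ(c,c,c,c)=p^2+4p\Theta+O(\epsilon^3)$ both vary by $o(q)$, we deduce
\[
\|r\|^2=\epsilon^2+o(q),\qquad\Theta=q+o(q).
\]
This closes the continuity argument, so all the estimates above hold on $[0,T_N]$.

\step{Fourth step: precession.}
We have
\[
\sum_{n\ge2}\Phi(n)|c_n|^2=\Theta-\gamma_{n_0}\|r\|^2-\gamma'(E-n_0\|r\|^2)=o(q).
\]
By \eqref{convex}, the indices with $|n-n_0|\ge\theta n_0$ contribute $o(q)$ to $\sum_{n\ge2}(\gamma_n+\nu n)|c_n|^2$. For $|n-n_0|\le2\theta n_0$, with $\theta$ small, we have $|\gamma_n-\nu(n+1)|\lesssim\theta\gamma_{n_0}$. As $\theta$ is arbitrary,
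\[
\sum_{n\ge2}|\gamma_n-\nu(n+1)|\,|c_nc_{n+1}|=o(q).
\]
Hence \eqref{zeta} becomes $\bar\zeta=-\nu Z+o(q)$, and \eqref{EZ} becomes
\[
\dot Z=-i\nu Z+o(\nu\delta^2).
\]
At time $T_N=\pi/\nu$ we get $Z=-Z(0)+o(\delta^2)=\delta^2+o(\delta^2)$. By \eqref{kinetic}, $\|\nabla r\|=2\delta+o(\delta)$ at that time.

Since $\|r\|_{\HH^1}\lesssim\delta$ and $\int|\zeta|\lesssim\delta^2$, it follows that $\|\nabla\UU^{-1}r\|\ge\delta$. By interpolation,
\[
\|D^s\UU^{-1}r\|\ge\frac{\delta^s}{(2\epsilon)^{s-1}}=2^{1-s}\frac{N^{s-1}}{\log N}.
\]
Finally, $g(T_N)=c_0\,\UU^{-1}h_0+\UU^{-1}r$ and $\|D^s\UU^{-1}h_0\|\le C_s$. The proposition follows.
\end{proof}

\section{Concentrated data and proof of Theorem \ref{sharp}}

\begin{prop}\label{transfer}
Let $s>1$, and let $N$ be large. Let $k$ be an integer such that $a^2:=4T_N/k\le c_0N^{-7}$, where $c_0$ is a small absolute constant. For $\lambda^2\ge N$, the solution of \eqref{nls} with datum $\varphi=a\lambda g_N(\lambda\,\cdot)$ is global and satisfies
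\[
\sup_t\|u(t)\|_{\HH^1}\le Ca\lambda,\qquad\|\varphi\|_{\HH^s}\le C_s\,a\lambda^s,\qquad\|u(t_k)\|_{\HH^s}\ge c_s\,a\lambda^s\frac{N^{s-1}}{\log N}.
\]
\end{prop}

\begin{proof}
The mass $a^2$ is small. So the first two bounds follow from \eqref{data}, the conservation laws and the Gagliardo--Nirenberg inequality.

Let $\tilde u$ be the solution with datum $ag_N$, and let $\tilde f$ be its profile. It is radial and Schwartz, and $\sup_t\|\tilde u\|_{\HH^1}\lesssim a$. On $[t_j,t_{j+1}]$, measure a function $z$ by the $L^4_{t,x}$ norms of $z$, $\nabla z$ and $xz$. The Strichartz estimates show that $\tilde u$ is $O(a)$ in this norm, and that $\tilde u-e^{-itA}\tilde f(t_j)$ is $O(a^3)$. Inserting this in Duhamel's formula and using \eqref{Q}, we get
\[
\tilde f(t_{j+1})=\tilde f(t_j)-\tfrac{i\kappa}4\TT(\tilde f(t_j))+O_{\HH^1}(a^5).
\]
Let $\ell=a^2/4$, and let $g$ be the piecewise affine function with $g(j\ell)=a^{-1}\tilde f(t_j)$. Then $\|i\partial_tg-\kappa\TT(g)\|_{\HH^1}\le C\ell\le N^{-7}$, and $k\ell=T_N$. Proposition \ref{growth} gives $\|D^s\tilde f(t_k)\|\ge c_saN^{s-1}/\log N$.

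Now apply the scaling $v\mapsto\lambda v(\lambda^2\tau,\lambda y)$ to all the solutions of \eqref{flat} attached to $\tilde u$. Their profiles still match at $\tau=\pm\infty$. They are therefore attached to a solution of \eqref{nls}, and its datum is $\varphi$. Hence $f(t_k)=\lambda\tilde f(t_k,\lambda\,\cdot)$, which gives the last bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
For (i), fix $N$ such that $c_sN^{s-1}/\log N\ge KC_s+1$. For large $k$, apply Proposition \ref{transfer} with $\lambda=R/(Ca)$. Then $\|u(t_k)\|_{\HH^s}\ge K\|\varphi\|_{\HH^s}+a\lambda^s$. Since $a\sim k^{-1/2}$, we have $a\lambda^s\ge c\,k^{(s-1)/2}$.

For (ii), take $N=\lfloor k^{1/(s+10)}\rfloor$, so that $a^2\sim N^{-s-7}$. Define $\lambda$ by $C_sa\lambda^s=R$. For large $k$ we have $\lambda^2\ge N$, and Proposition \ref{transfer} gives $\|u(t_k)\|_{\HH^s}\gtrsim N^{s-1}/\log N$. This exceeds $t_k^{(s-1)/(s+11)}$ when $k$ is large.
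\end{proof}

\section{Perturbation of an arbitrary datum and proof of Theorem \ref{generic}}

Fix $s>1$ and $0<\beta<\frac{s-1}{2s+1}$. This range is exactly what allows us to choose $\mu>0$ with
\begin{equation}\label{mu}
2\beta\mu+3<\mu,\qquad\beta\mu<s-1 .
\end{equation}
Fix also $\varphi\in C_c^\infty(\R^2)$ and $b\in(0,1]$. For large $N$, let $g$ solve \eqref{cr} with $g(0)=bg_N$. With $e_1=(1,0)$, set
\[
T=b^{-2}T_N,\qquad\lambda=\exp(N^\mu),\qquad\varphi_N(x)=\varphi(x)+\lambda^{1-s}g\big(0,\lambda(x-\lambda e_1)\big).
\]
By \eqref{data} and Proposition \ref{growth}, applied to $b^{-1}g(b^{-2}\,\cdot)$,
\begin{equation}\label{two}
\|\varphi_N-\varphi\|_{\HH^s}\le C_sb,\qquad\|g(T)\|_{H^s}\ge c_sb\,\frac{N^{s-1}}{\log N}.
\end{equation}

\begin{prop}\label{shadow}
Assume that, for all large $N$, the solution $u$ with datum $\varphi_N$ exists for $t\ge0$ and satisfies $\|u(t)\|_{\HH^s}\le M\log^\beta(2+t)$, with $M$ independent of $N$. Then $\|g(T)\|_{H^s}\lesssim N^{\beta\mu}$.
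\end{prop}

\begin{proof}
Let $\omega=N^{\beta\mu}$, $\ell=\lambda^{-2s}/4$ and $k_*=\lfloor T/\ell\rfloor$. On $[0,t_{k_*+1}]$ we have $\|u(t)\|_{\HH^s}\lesssim\omega$. By \eqref{mu}, $e^{C\omega^2T}=\lambda^{o(1)}$ for every fixed $C$. We write $X\lessapprox Y$ for $X\le\lambda^{o(1)}Y$. Below, $0\le k\le k_*$, and for $k=0$ only the times $\tau\ge0$ are considered.

\step{First step: rescaling.}
With $v_k$ as in \eqref{lens}, put
\[
V_k(\tau,y)=\lambda^{s-1}v_k\Big(\frac\tau{\lambda^2},\lambda e_1+\frac y\lambda\Big),\qquad\varrho(\tau,y)=\frac{|\lambda^2e_1+y|}{\sqrt{\lambda^4+4\tau^2}} .
\]
Then $i\partial_\tau V_k+\Delta V_k=4\kappa\ell|V_k|^2V_k$. The profile $e^{-i\tau\Delta}V_k(\tau)$ has the same limit as $\tau\to+\infty$ as that of $V_{k+1}$ as $\tau\to-\infty$. In the original variables, $|x|=\lambda\varrho$.

By \eqref{weighted}, Duhamel's formula and the algebra property, $\la x\ra^su$ is $O(\omega^3)$ in $L^4$ over the times under consideration in $I_k$. Changing variables, we find
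\begin{equation}\label{V}
\|(\varrho^s+\lambda^{-s})V_k\|_{L^4_{\tau,y}}\lesssim\omega^3,\qquad\|(\varrho^s+\lambda^{-s})V_k(\tau)\|\lesssim\omega .
\end{equation}
Let $\chi(y)=\chi_0(y/\lambda^2)$, where $\chi_0$ is smooth and supported in $\{|y|<1/2\}$. For $|\tau|\le\lambda$ we have $\varrho\ge1/3$ on the support of $\chi$. Also
\[
\|D^s(\chi V_k)\|=\|D^s(\chi_0(\cdot/\lambda-e_1)v_k)\|\lesssim\|v_k\|_{H^s}\lesssim\omega .
\]
Hence
\begin{equation}\label{local}
\|\chi V_k(\tau)\|_{H^s}\lesssim\omega,\qquad|\tau|\le\lambda .
\end{equation}

Fix $\chi_0$ equal to $1$ on $\{|y|\le1/4\}$ and supported in $\{|y|\le1/3\}$, and set $G_k=\chi V_k(0)$. Since $\varphi$ has compact support, $G_0=\chi g(0)$ for large $N$. Applying \eqref{local} with a slightly larger cutoff gives $\|(i\partial_\tau+\Delta)(\chi V_k)\|\lesssim\lambda^{-2}\omega^3$ for $|\tau|\le\lambda$. The Strichartz estimates then yield
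\begin{equation}\label{box}
\|V_k-e^{i\tau\Delta}G_k\|_{L^4(\mathcal R)}\lessapprox\lambda^{-1},\qquad\mathcal R=\{|\tau|\le\lambda,\ |y|\le\lambda^2/4\}.
\end{equation}

\step{Second step: waves that avoid the bulk of the solution.}
Let $\eta=\lambda^{-1/(200s)}$. We call $\psi$ admissible if
\[
\operatorname{supp}\hat\psi\subset\{|\xi_2|\ge\eta,\ |\xi|\le\eta^{-1}\},\qquad\|\partial^\alpha\hat\psi\|\le C_\alpha\eta^{-|\alpha|}\quad\text{for all }\alpha,
\]
with fixed constants $C_\alpha$. Here $\xi_2$ is the second coordinate of $\xi$. Let $\Psi=e^{i\tau\Delta}\psi$. If $|y-2\tau\xi|\ge d$ on the support of $\hat\psi$, repeated integration by parts gives
\begin{equation}\label{phase}
|\Psi(\tau,y)|\le C_n\eta^{-1}\Big(\frac1{\eta d}+\frac{|\tau|}{d^2}\Big)^n\qquad\text{for every }n .
\end{equation}
On this support,
\[
|\lambda^2e_1+2\tau\xi|\ge\max\big(2\eta|\tau|,\ \lambda^2-2|\tau|/\eta\big)\ge\tfrac14\eta^2(\lambda^2+|\tau|).
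\]
On the set $\{\varrho\le\eta^3\}$ we have $|\lambda^2e_1+y|\le2\eta^3(\lambda^2+|\tau|)$. So on that set we may take $d=\frac18\eta^2(\lambda^2+|\tau|)$ in \eqref{phase}, and we obtain
\begin{equation}\label{cone}
\|\Psi\|_{L^4(\{\varrho\le\eta^3\})}=O(\lambda^{-n})\qquad\text{for every }n .
\end{equation}
For $|\tau|\le\lambda$ and $|y|\ge\lambda^2/4$ we may take $d=|y|/2$. For $|\tau|\ge\lambda$ we use the dispersive bound $\|\Psi(\tau)\|_{L^4}\lesssim|\tau|^{-1/2}\|\psi\|_{L^{4/3}}\lesssim|\tau|^{-1/2}\eta^{-1}$. Together these give
\begin{equation}\label{outside}
\|\Psi\|_{L^4(\R^3\setminus\mathcal R)}\lesssim\eta^{-1}\lambda^{-1/4}.
\end{equation}

\step{Third step: the discrete resonant equation.}
On $\{\varrho\ge\eta^3\}$, \eqref{V} gives $\|V_k\|_{L^4}\lessapprox\eta^{-3s}$. On the complement $\|V_k\|_{L^4}\lessapprox\lambda^s$, and this loss is absorbed by \eqref{cone}. Since $\eta^{-10s}=\lambda^{1/20}$, H\"older's inequality and \eqref{outside} give
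\[
\iint|V_k|^3|\Psi|\lessapprox\lambda^{1/20},\qquad\iint_{\R^3\setminus\mathcal R}\big(|V_k|^3+|e^{i\tau\Delta}G_k|^3\big)|\Psi|\lessapprox\lambda^{-1/5}.
\]
Combining the second bound with \eqref{box}, we find for $k\ge1$
\[
\Big|4\iint|V_k|^2V_k\overline\Psi-\la\TT(G_k),\psi\ra\Big|\lessapprox\lambda^{-1/5}.
\]
Moreover $\la V_k(0)-G_k,\psi\ra=O(\lambda^{-n})$ for every $n$, by \eqref{V} and the decay of $\psi$.

We now integrate the identity $\partial_\tau\la V_j,\Psi\ra=-4i\kappa\ell\la|V_j|^2V_j,\Psi\ra$ and sum over $0\le j\le k$. For $j=0$ and $j=k$ only a half-line in $\tau$ is involved, and these two terms are $\lessapprox\ell\lambda^{1/20}$. As $k\ell\le T\lessapprox1$, we get
\[
\la G_k-G_0,\psi\ra=-i\kappa\ell\sum_{j<k}\la\TT(G_j),\psi\ra+O(\lambda^{-1/6}).
\]
The sequence $g(k\ell)$ satisfies the same relation, with an error $O(\ell T)$. Also $\|G_0-g(0)\|\lesssim\lambda^{-2}$. Setting $\Delta_k=G_k-g(k\ell)$ and using \eqref{lip}, we obtain for every admissible $\psi$
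\begin{equation}\label{weak}
|\la\Delta_k,\psi\ra|\lesssim\lambda^{-1/6}+\omega^2\|\la y\ra^{1/4}\psi\|\;\ell\sum_{j<k}\|\la y\ra^{-1/4}\Delta_j\| .
\end{equation}

\step{Fourth step: Gronwall's inequality.}
Let $\psi_0$ satisfy $\|\la y\ra^{1/4}\psi_0\|=1$, so that $\hat\psi_0$ is a unit vector of $H^{1/4}$. Multiply $\hat\psi_0$ by the indicator function of
\[
\{|\xi_2|\ge2\eta,\ \max(|\xi_1|,|\xi_2|)\le(2\eta)^{-1}\},
\]
and convolve with a standard mollifier supported in $\{|\xi|\le\eta\}$. The result is the Fourier transform of an admissible $\psi$. Indicator functions of half-planes are bounded multipliers on $H^{1/4}$ (see \cite{Str}), so $\|\la y\ra^{1/4}\psi\|\lesssim1$.

We claim that $\|\psi-\psi_0\|_{H^{-1}}\lesssim\eta^{1/4}$. Removing the strip $|\xi_2|<2\eta$ costs $O(\eta^{1/4})$ in $L^2$, because $H^{1/4}(\R)\subset L^4(\R)$. Removing the large frequencies costs $O(\eta)$ in $H^{-1}$. The mollification costs $O(\eta^{1/4})$ in $L^2$.

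By \eqref{local} and the conservation of $\|g\|_{H^1}$, we have $\|\Delta_k\|_{H^1}\lesssim\omega$. Taking the supremum over $\psi_0$ in \eqref{weak} therefore gives
\[
\|\la y\ra^{-1/4}\Delta_k\|\lesssim\omega\eta^{1/4}+\omega^2\ell\sum_{j<k}\|\la y\ra^{-1/4}\Delta_j\| .
\]
Hence $\|\la y\ra^{-1/4}\Delta_k\|\lesssim\omega\eta^{1/4}e^{C\omega^2T}\lessapprox\eta^{1/4}$. In particular $\|\la y\ra^{-1/4}(G_{k_*}-g(T))\|\lessapprox\eta^{1/4}$.

To conclude, test against $\psi_1=\la D\ra^{2s}g(T)$. By \eqref{exp} and \eqref{data}, $\|\la y\ra^{1/4}\psi_1\|\lessapprox1$. Thus
\[
\|g(T)\|_{H^s}^2=\la G_{k_*},\psi_1\ra+o(1)\le C\omega\|g(T)\|_{H^s}+o(1),
\]
where we used \eqref{local}. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
For $M\in\mathbb N$, let $\mathcal B_{M,\beta}$ be the set of data in $\HH^s$ whose solution exists for $t\ge0$ and satisfies $\|u(t)\|_{\HH^s}\le M\log^\beta(2+t)$. By local well-posedness this set is closed.

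Suppose that it has an interior point. By density it then contains a ball centered at some $\varphi\in C_c^\infty$. By \eqref{two}, if $b$ is small enough, $\varphi_N$ lies in this ball for all large $N$. Proposition \ref{shadow} and \eqref{two} give $N^{s-1}/\log N\lesssim N^{\beta\mu}$, which contradicts \eqref{mu}.

So $\mathcal B_{M,\beta}$ is nowhere dense. By Baire's theorem, the complement of the union of these sets, over all $M$ and all rational $\beta\in(0,\frac{s-1}{2s+1})$, is a dense $G_\delta$ set. It has the required property.
\end{proof}

\section*{Appendix}

We prove \eqref{coef}. The second formula in \eqref{Q} shows that $C_{jkln}=0$ unless $j+l=k+n$, and that in this case
\[
C_{jkln}=2\int_0^\infty L_jL_kL_lL_n\,e^{-2\rho}\,d\rho .
\]
Recall the generating function $\sum L_n(\rho)z^n=(1-z)^{-1}e^{-\rho z/(1-z)}$. For $|x|,|y|,|z|\le1/4$ it gives
\[
\sum_{a,b,n\ge0}x^ay^bz^n\cdot2\int_0^\infty L_aL_bL_n\,e^{-2\rho}\,d\rho=\frac2{2-x-y-z+xyz}.
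\]
To select the terms with $n=a+b$, take $x,y$ small, replace $(x,y)$ by $(x/z,y/z)$, and average over the circle $|z|=1/4$. With $\theta=x+y-xy$, the only pole inside the circle is $z=1-\sqrt{1-\theta}$. Hence
\[
\sum_{a,b\ge0}C_{a,a+b,b,0}\,x^ay^b=\frac1{2\pi i}\oint\frac{2\,dz}{2z-z^2-\theta}=\frac1{\sqrt{1-\theta}}=\frac1{\sqrt{(1-x)(1-y)}}.
\]
Since $\sum\gamma_nx^n=(1-x)^{-1/2}$, this proves \eqref{coef}. Squaring the last series gives $\sum_{a+b=n}\gamma_a\gamma_b=1$. \qed

\end{document}
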